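\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=0.1cm,label=\upshape(\alph*)}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\HB}{\mathbf{4HB}}
\newcommand{\cB}{\mathbf{B}}
\newcommand{\Ver}{\mathbf{Ver}}
\newcommand{\oA}{\mathtt{A}}
\newcommand{\oD}{\mathtt{D}}
\newcommand{\oH}{\mathtt{H}}
\newcommand{\oI}{\mathtt{I}}
\newcommand{\oL}{\mathtt{L}}
\newcommand{\oM}{\mathtt{M}}
\newcommand{\oN}{\mathtt{N}}
\newcommand{\oO}{\mathtt{O}}
\newcommand{\oP}{\mathtt{P}}
\newcommand{\oQ}{\mathtt{Q}}
\newcommand{\oY}{\mathtt{Y}}
\newcommand{\SxS}{S^{2}{\times}S^{2}}

\newtheorem{theorem}{Theorem}[section]
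\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\begin{document}

\title[Quantum invariants of $2$-handlebodies are topological]
{Quantum invariants of $4$-dimensional $2$-handlebodies are topological}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every braided monoidal functor from $4$-dimensional
$2$-handlebodies to a tensor category of moderate growth takes the same value on
homeomorphic handlebodies. Nothing is assumed about semisimplicity, the
characteristic or the fundamental group. This covers the invariants of all
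unimodular finite ribbon categories, including the mixed Verlinde categories
built from $\mathrm{SL}_{2}$ tilting modules. These invariants, and the
associated non-semisimple skein TQFTs, therefore cannot detect exotic smooth
structures. Their analogs for $2$-complexes cannot disprove the Andrews--Curtis
conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\kk$ is an algebraically closed field of arbitrary characteristic.
A \emph{$2$-handlebody} is an oriented smooth $4$-manifold built from one
$0$-handle and finitely many $1$- and $2$-handles. Two of them are
\emph{$2$-equivalent} if they are related by handle moves that never create a
$3$-handle. Every unimodular finite ribbon category over $\kk$ gives an invariant
of $2$-equivalence classes \cite{BM}, \cite{BD}, \cite{CGHP}. Among these
categories are the mixed Verlinde categories. Sutton--Tubbenhauer--Wedrich--Zhu
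\cite{STWZ} obtained them from $\mathrm{SL}_{2}$ tilting modules at a root of
unity in positive characteristic, a setting they proposed as a source of new
non-semisimple field theories.

The main question about such invariants is whether they see smooth topology. The
usual obstruction is stabilization. Homeomorphic oriented $4$-manifolds become
diffeomorphic after connected sums with $\SxS$, and these sums can be cancelled
from an invariant which is non-zero on $\SxS$. This argument says nothing if the
value on $\SxS$ is zero. D\'ecoppet--Ha\"ioun \cite{DH} found mixed Verlinde
categories for which it is zero, and put them forward as candidates for detecting
exotic smooth structures.

We answer the question negatively, for all of these categories at once. Our main
result is Theorem~\ref{thm:main}:
\begin{quote}
\emph{A braided monoidal functor from the category of $2$-handlebodies to a
braided tensor category of moderate growth takes the same value on homeomorphic
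handlebodies.}
\end{quote}
The theorem allows tangles in the boundary, so cork twists are invisible as well.
It also shows that the invariants do not depend on the handle decomposition.

In Section~\ref{sec:algebra} we write the value of such a functor $J$, on a
handlebody $W$ with attaching link $K$, as
\begin{gather}\label{eq:intro}
J(W)=\Phi_{K}(\delta_{K}).
\end{gather}
Informally, $J$ determines a finite group scheme $G$ inside a symmetric tensor
category. The factor $\delta_{K}$ is the delta function of the scheme of
representations of $\pi_{1}(W)$ in $G$, and $\Phi_{K}$ is a functional on
functions supported there. If $G$ is a finite group, then $\delta_{K}$ is an
indicator function. If $G$ is infinitesimal, then delta functions are nilpotent,
like $x^{p-1}$ in $\kk[x]/(x^{p})$, and this is why $J$ can vanish on $\SxS$.
The functional $\Phi_{K}$ always survives stabilization. The factor $\delta_{K}$
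need not, but it only depends on the relators of $\pi_{1}(W)$ to first order.

In Section~\ref{sec:topology} we turn a homeomorphism into a pair of Kirby
diagrams for which both factors agree. Stable smoothing takes care of $\Phi_{K}$,
and the topological invariance of Whitehead torsion takes care of $\delta_{K}$.

In Section~\ref{sec:apps} we remove the target category from the statement. A
multiplicative invariant of $2$-handlebodies is a homeomorphism invariant as soon
as its gluing matrices in genus $g$ have rank at most exponential in $g$
(Theorem~\ref{thm:rank}). If it only depends on the underlying $2$-complex, then
it is a simple homotopy invariant. We also treat closed manifolds, and show that
the mixed Verlinde invariants of height at least two in characteristic $p\geq 5$
vanish on all simply connected $2$-handlebodies with $b_{2}>0$.

\subsection*{Some history and related work}

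Unitary $4$-dimensional TQFTs cannot distinguish smoothly $s$-cobordant manifolds
\cite{FKNSWW}, and Reutter \cite{Re} proved that semisimple ones are stable
diffeomorphism invariants. This directed attention to non-semisimple and
partially defined theories.

Quinn \cite{Qu} had proposed to attack the Andrews--Curtis conjecture with
symmetric categories in positive characteristic. Bobtcheva--Messia \cite{BM}
defined invariants of $2$-handlebodies from Hopf algebras, and
Bobtcheva--Piergallini \cite{BP} gave an algebraic presentation of the category
of $2$-handlebodies, see also \cite{BBDP}. Beliakova--De Renzi \cite{BD}
constructed functors on this category from finite ribbon categories, and
Costantino--Geer--Ha\"ioun--Patureau-Mirand \cite{CGHP} constructed skein TQFTs.
Besides exotic pairs, a recurring target is Gompf's conjecture \cite{Go91} that
certain diffeomorphic handlebodies are not $2$-equivalent.

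Negative results were known in special cases. Factorizable categories only see
the boundary, the signature and the Euler characteristic \cite{BD}.
Bobtcheva--Quinn \cite{BQ} treated invariants that are reductions of semisimple
ones. The mixed Verlinde categories are far from factorizable, since D\'ecoppet
\cite{De} showed that their M\"uger centers are higher Verlinde categories in the
sense of \cite{BEO}.

\subsection*{Further directions}

We do not decide the conjectures of Andrews--Curtis and Gompf.
Theorem~\ref{thm:rank} shows that a multiplicative invariant that distinguishes
the relevant handlebodies must have gluing ranks that are infinite or grow
superexponentially. We also do not know whether the invariants considered here
can distinguish stably diffeomorphic handlebodies of equal Euler characteristic.

\subsection*{Further remarks}

Several ideas below have precedents.

\begin{enumerate}

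\item Viewing a braided category as non-degenerate relative to its M\"uger center
is the principle behind modularization \cite{Br}. See \cite{Sh19} for finite
categories and \cite{Kin} for field theories. Lemma~\ref{lem:nakayama} adapts a
counting argument of Etingof--Penneys \cite{EP}, and the rank condition is
modeled on \cite{FLS}.

\item Trading $3$-handles for $2$-handles goes back to \cite{Ki} and \cite{FR}.
The commutator criterion for simple homotopy equivalence of $2$-complexes is
classical, see \cite{HM}. We include the arguments, because we need both
conclusions for the same pair of diagrams.

\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation for Hopf algebras and Kirby diagrams.

\subsection{Hopf algebras in tensor categories}

Tensor categories are as in \cite{EGNO}. In particular, they are abelian and
rigid, objects have finite length, and $\one$ is simple. Such a category has
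\emph{moderate growth} if $\dim\End(\oY^{\otimes d})$ grows at most exponentially
in $d$, for every object $\oY$. Finite tensor categories have this property. An
object of a braided tensor category $\cB$ is \emph{transparent} if its double
braiding with every object is the identity. The transparent objects form a
symmetric tensor category, the \emph{M\"uger center}.

Let $\oH$ be a Hopf algebra in $\cB$, with product $\mu$, coproduct $\Delta$,
counit $\varepsilon$ and antipode $S$. We write $\oH^{+}=\ker\varepsilon$ and use
the following facts from \cite{BKLT}.

\begin{enumerate}[label=(H\arabic*)]

\item The functor $\oY\mapsto\oY\otimes\oH$ is an equivalence from $\cB$ to the
category of right Hopf modules over $\oH$.

\item The largest subobject of $\oH$ killed by multiplication with $\oH^{+}$ from
a given side is invertible. Its inclusion is called an \emph{integral}, and
\emph{cointegrals} are defined dually. The composite of an integral with a
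cointegral is an isomorphism, and the coproduct of an integral is a
non-degenerate copairing.

\end{enumerate}

\begin{convention}
We sometimes write morphisms as if objects had elements. Transparent tensor
factors are moved past other factors without comment, as the choice of crossing
does not matter.
\end{convention}

\subsection{Handlebodies and their diagrams}

A \emph{diagram} in $\mathbb{R}^{2}\times[0,1]$ consists of a dotted unlink with
$n$ components, a framed link $K$, and a family $T$ of $t$ framed arcs. Each arc
joins two adjacent points at the bottom. The dotted circles and $K$ describe a
$2$-handlebody $W$. Its boundary contains a \emph{base ball}, on which the arcs
of $T$ end. We think of $K$ and $T$ as lying in $M_{n}$, the complement of a ball
in $\#^{n}(S^{1}\times S^{2})$.

Diagrams up to $2$-equivalence are the morphisms $t\to 0$ of a braided monoidal
category $\HB$ with objects $0,1,2,\dots$, see \cite{BP} and \cite{BD}. The
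generating object is self-dual, so these morphisms determine all others. The
$2$-equivalences include isotopies in $M_{n}$, slides of $K$ and $T$ over
components of $K$, slides of $1$-handles, and the creation of cancelling pairs of
$1$- and $2$-handles.

\begin{definition}
A \emph{homeomorphism} $(W,T)\to(W',T')$ is an orientation preserving
homeomorphism $W\to W'$ that restricts to a diffeomorphism of the boundaries, is
the identity on the base ball, and carries $T$ to $T'$.
\end{definition}

For $t=0$, every orientation preserving homeomorphism is isotopic to one of this
form.

We fix a braided monoidal functor $J\colon\HB\to\cB$, where $\cB$ is a braided
tensor category of moderate growth. Put $\oL=J(1)$. We may assume that $\oL$
generates $\cB$ as a tensor category. A diagram has a value
$J(W,T)\colon\oL^{\otimes t}\to\one$, with one input for each arc. To
\emph{color} an arc by a morphism into $\oL$ means to precompose with this
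morphism.

The generating object of $\HB$ is a Hopf algebra \cite{BP}, and hence so is
$\oL$. We use the conventions dual to those of \cite{BD}, which amount to the
following rules.
\begin{center}
\begin{tabular}{l|c@{\qquad}l|c}
operation on arcs & precompose with & diagram & value\\
\hline
double an arc & $\mu$ & trivial arc & $\varepsilon$\\
delete an arc & the unit & arc of framing one & $\theta$\\
join two adjacent arcs & $\Delta$ & arc through a dotted circle & $\Lambda$\\
reverse an arc & $S$ & two clasped arcs & $\omega$\\
close an arc to a $2$-handle & $\lambda\colon\one\to\oL$ & split union & $\otimes$
\end{tabular}
\end{center}
Here $\lambda$ is a two-sided integral with $S\lambda=\lambda$ and
$\Lambda\lambda=1$, and the pairing $\Lambda\mu$ is non-degenerate. The morphism
$\omega$ is a Hopf pairing. Turning the clasp over exchanges its arcs and
reverses both, so
\begin{gather}\label{eq:flip}
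\omega\circ c_{\oL,\oL}=\omega\circ(S^{a}\otimes S^{b})
\quad\text{for some odd }a,b,
\end{gather}
where $c$ is the braiding. Thus the left and right radicals of $\omega$ agree. We
denote the quotient by the radical by $q\colon\oL\to\oQ$. It is a Hopf algebra on
which $\omega$ is non-degenerate.

We write $H_{l}$ for a split union of $l$ Hopf links with all framings zero.
Adding $H_{l}$ to a diagram replaces $W$ by $W\#l(\SxS)$. Accordingly, we put
$J(\SxS)=\omega(\lambda\otimes\lambda)$.

\begin{example}\label{ex:finite}
A unimodular finite ribbon category gives such a functor, with $\oL$ its coend
\cite{BD}. Pulling the coupons of a ribbon graph in $\partial W$ to the base ball
turns the graph into a family of arcs. So the morphisms $J(W,T)$ determine the
evaluations of all ribbon graphs in $\partial W$, including those renormalized by
a modified trace as in \cite{CGHP}.
\end{example}

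\section{Algebraic structure}\label{sec:algebra}

In this section we construct the two factors in \eqref{eq:intro} and prove their
invariance properties.

\subsection{Transparent arcs}

Let $\oO\subset\oL$ be the equalizer of $(\id\otimes q)\Delta$ and
$\id\otimes 1$. Equivalently, it is the largest subobject such that
\begin{gather}\label{eq:O}
(\id\otimes\omega)(\Delta\otimes\id)=\id\otimes\varepsilon
\quad\text{on }\oO\otimes\oL.
\end{gather}

\begin{lemma}\label{lem:transparent}
\leavevmode
\begin{enumerate}

\item The value of a diagram does not change when an arc colored by $\oO$ passes
through itself or through any other undotted strand.

\item The object $\oO$ is transparent, and it is a central Hopf subalgebra of
$\oL$. The restriction of $\theta$ to $\oO$ is an algebra morphism with
convolution square $\varepsilon$.

\end{enumerate}
\end{lemma}

\begin{proof}
For (a), regard all $2$-handles as arcs colored by $\lambda$. A crossing change
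inserts a clasp. Slide the clasp along the given arc to its end, dragging a
finger of the other strand behind it. Cutting both strands with $\Delta$ splits
off the clasp as a separate diagram. Its value is $\omega$, possibly with a power
of $S$ on the second input. Without the clasp we get
$\varepsilon\otimes\varepsilon$ in the same place, and the two results agree by
\eqref{eq:O}.

Each claim in (b) is an equality of two morphisms into a tensor power of $\oL$,
with some inputs restricted to $\oO$. We turn outputs into inputs using the
non-degenerate pairing $\Lambda\mu$. The two sides are then values of diagrams
that differ by crossing changes as in (a). Indeed, by \eqref{eq:O}, closure under
$\Delta$, $S$ and $\mu$ says that a clasp can be removed from the middle of an
arc, from either end, and from two parallel arcs. Centrality exchanges two
parallel arcs, and transparency undoes a double braiding. Finally, doubling an
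arc of framing one gives two such arcs with a clasp, and a crossing change in a
curl alters the framing by two.
\end{proof}

Thus $\oO$ is a commutative Hopf algebra in a symmetric tensor category. It plays
the role of the functions on the group scheme $G$ from the introduction. Applying
the counit to its definition gives $q(\oO^{+})=0$.

\subsection{Factoring the integral}

\begin{lemma}\label{lem:injective}
Let $\oO'\subset\oO$ be a Hopf subalgebra with integral
$\delta'\colon\oD'\to\oO'$, and let $\oH=\oL/\oO'^{+}\oL$. Multiplication by
$\delta'$ induces a monomorphism $\oD'\otimes\oH\to\oL$. It carries the integrals
of $\oH$ onto the image of $\lambda$.
\end{lemma}

\begin{proof}
The morphism is well-defined and non-zero. It respects right multiplication and
the right coaction of the Hopf algebra $\oH$, so its kernel is a Hopf submodule.
By (H1) the Hopf module $\oD'\otimes\oH$ is simple, and the kernel is zero. The
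image of an integral of $\oH$ is non-zero and killed by $\oL^{+}$, so (H2) gives
the last claim.
\end{proof}

Let $\delta\colon\oD\to\oO$ be the integral of $\oO$. The object $\oD$ is
invertible and transparent.

\begin{proposition}\label{prop:factor}
We have $\oQ=\oL/\oO^{+}\oL$. This Hopf algebra has a two-sided integral
$\nu\colon\oD\to\oQ$, and
$h=\omega(\nu\otimes\nu)\colon\oD\otimes\oD\to\one$ is an isomorphism. For a
suitable identification $\oD\otimes\oD\cong\one$ we have
\begin{gather}\label{eq:lambda}
\lambda=\delta\cdot\nu.
\end{gather}
\end{proposition}

\begin{proof}
Let $\tau$ be a cointegral of $\oQ$ with $(\id\otimes\tau)\Delta=1\otimes\tau$,
and consider
\begin{gather*}
\beta=(\id\otimes\tau q)\Delta\lambda.
\end{gather*}
By (H2), $\beta$ is non-zero, so it defines an invertible subobject of $\oL$. By
coassociativity and the choice of $\tau$, this subobject lies in $\oO$. Since
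$\lambda$ is an integral, we have
\begin{gather*}
\Delta(\lambda)\cdot(y\otimes 1)=\Delta(\lambda)\cdot(1\otimes Sy)
\end{gather*}
in the algebra $\oL\otimes\oL$. As $\ker q$ is an ideal stable under $S$, it
follows that $\beta\cdot\ker q=0$. In particular $\beta\cdot\oO^{+}=0$, so $\beta$
defines the same subobject as $\delta$. Thus $\delta\cdot\ker q=0$, and
Lemma~\ref{lem:injective} gives $\ker q=\oO^{+}\oL$.

The same lemma shows that the integral $\nu$ of $\oQ$ is two-sided, that its
source is inverse to $\oD$, and that \eqref{eq:lambda} holds. Since $\omega$ is a
non-degenerate Hopf pairing on $\oQ$, the form $\omega(\nu\otimes-)$ is a
cointegral. By (H2), $h$ is an isomorphism. In particular, $\oD$ is its own
inverse.
\end{proof}

Note that $q\lambda=(\varepsilon\delta)\cdot\nu$. Therefore
\begin{gather}\label{eq:vanishing}
J(\SxS)=0\quad\Longleftrightarrow\quad q\lambda=0
\quad\Longleftrightarrow\quad\varepsilon\delta=0.
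\end{gather}

We do not know whether $\oD\cong\one$ always holds. The next lemma controls the
resulting ambiguities. Given adjacent arcs $a$ and $b$, we can \emph{conjugate}
$a$ by $b$: run along $b$, then along $a$, and then back along a parallel of $b$.
Let $\ad\colon\oL\to\oL\otimes\oL$ be the corresponding morphism, the adjoint
coaction. It is built from $\Delta$, $S$, $\mu$ and braidings.

\begin{lemma}\label{lem:signs}
\leavevmode
\begin{enumerate}

\item The morphism $\ad$ descends to $\oQ\to\oQ\otimes\oL$, and
$\ad(\nu)=\nu\otimes\chi$ for a grouplike $\chi\colon\one\to\oO$ with
$\chi^{2}=1$ and $\theta\chi=1$.

\item We have $c_{\oD,\oD}=\id$ and $S\nu=\nu$.

\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:transparent}.(b) we have $\ad(oy)=\ad(o)\ad(y)$ on
$\oO\otimes\oL$, and $\ad(\oO^{+})\subset\oO^{+}\otimes\oO$. Hence $\ad$ descends.
Conjugation is an automorphism of the algebra $\oO\otimes\oO$ that preserves the
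ideal $\oO^{+}\otimes\oO$, so it preserves the annihilator $\oD\otimes\oO$. Thus
$\ad(\delta)=\delta\otimes\chi^{-1}$ for a grouplike $\chi$. A twist can be moved
along an arc, so conjugation by $\theta$ is trivial on $\oO$, and $\theta\chi=1$.

Conjugating an arc does not change its closure, so $\ad(\lambda)=\lambda\otimes 1$.
Now \eqref{eq:lambda} and Lemma~\ref{lem:injective} give $\ad(\nu)=\nu\otimes\chi$.
Conjugating both arcs of a clasp by parallel arcs is an isotopy. This gives
$h\otimes\chi^{2}=h\otimes 1$, and proves (a).

Since $\oO$ is commutative, $S\delta=s\delta$ with $s^{2}=1$. From
$S\lambda=\lambda$ we get $S\nu=s\nu$. By \eqref{eq:flip} we have
$hc_{\oD,\oD}=h$, so $c_{\oD,\oD}=\id$. Regard $\oO\otimes\oO$ as functions of two
group variables. Since $\oO^{+}$ kills $\delta$, each of the substitutions
\begin{gather*}
(x,y)\mapsto(xy,y)\mapsto(xy,x^{-1})\mapsto(y,x^{-1}),
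\end{gather*}
which multiplies one variable by the other or by its inverse, fixes
$\delta\otimes\delta$. Their composite acts on it by $sc_{\oD,\oD}$. Hence $s=1$.
\end{proof}

\subsection{The reduced invariant}

Fix the $n$ dotted circles. Let $F$ be the free group on $x_{1},\dots,x_{n}$, and
let $\tilde{F}=F\times\langle z\rangle$ with $z^{2}=1$. An arc spells a word
$w\in F$ as it passes through the dotted circles, and its closure has a framing
$e\in\Z$. We call $wz^{e}\in\tilde{F}$ its \emph{class}. The class is invariant
under isotopy in $M_{n}$ and multiplicative under joining arcs.

Let $\oA=\oO^{\otimes n}$. The algebra morphisms $\oO\to\oA$ form a group under
convolution, with neutral element $\varepsilon$. We define a homomorphism
$r\mapsto r^{*}$ from $\tilde{F}$ to this group by sending $x_{j}$ to the
inclusion of the $j$th factor, and $z$ to $\theta$.

Given a diagram with $d$ arcs, add $n$ further arcs of classes
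$x_{1},\dots,x_{n}$ and color them by $\oO$. By Lemma~\ref{lem:transparent} their
position is irrelevant. We obtain a morphism
\begin{gather*}
\Psi\colon\oA\otimes\oL^{\otimes d}\to\one,
\end{gather*}
which is invariant under isotopy in $M_{n}$. The value of the original diagram is
$\Psi(1\otimes-)$.

\begin{lemma}\label{lem:holonomy}
If an arc has class $r$, then in its slot we have, for $o$ in $\oO$,
\begin{gather*}
\Psi(a\otimes\dots\otimes oy\otimes\cdots)
=\Psi\big(a\,r^{*}(o)\otimes\dots\otimes y\otimes\cdots\big).
\end{gather*}
\end{lemma}

\begin{proof}
On the left-hand side the arc is doubled, and one copy is colored by $\oO$. By
Lemma~\ref{lem:transparent}.(a) we may replace that copy by any arc of the same
class. We take the arc obtained by joining parallels of the $n$ added arcs, or of
their reverses, as prescribed by the word, with one twist if the framing is odd.
The rules in Section~\ref{sec:prelim} now give the right-hand side.
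\end{proof}

Let $\tilde{R}\subset\tilde{F}$ be a normal subgroup, $R$ its image in $F$, and
$\pi=F/R$. Let $\oI\subset\oA$ be the ideal generated by all $r^{*}(\oO^{+})$
with $r\in\tilde{R}$, and put $\oN=\Ann(\oI)$. Since $r\mapsto r^{*}$ remains a
homomorphism modulo any ideal, it suffices to let $r$ run over normal generators
of $\tilde{R}$. Lemma~\ref{lem:holonomy} and Proposition~\ref{prop:factor} give:
\begin{gather}\label{eq:descent}
\text{On $\oN\otimes\oL^{\otimes d}$, the slot of any arc with class in
$\tilde{R}$ factors through $\oQ$.}
\end{gather}

A link is \emph{based} if its components are ordered and oriented, and each is
joined to the bottom by a band, its \emph{tail}. The tails open the components
into arcs.

\begin{definition}
Let $K\cup T$ be a diagram, where $K$ is based and has classes
$r_{1},\dots,r_{m}\in\tilde{R}$. Opening $K$ and inserting $\nu$ in its $m$ slots,
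by means of \eqref{eq:descent}, gives the \emph{reduced invariant}
\begin{gather*}
\Phi_{K,T}\colon\oN\otimes\oD^{\otimes m}\otimes\oL^{\otimes t}\to\one.
\end{gather*}
The \emph{delta function} of $K$ is the product
$\delta_{K}=\delta_{r_{1},\dots,r_{m}}=r_{1}^{*}(\delta)\cdots r_{m}^{*}(\delta)
\colon\oD^{\otimes m}\to\oA$.
\end{definition}

We consider the following \emph{moves} on such diagrams.
\begin{enumerate}[label=(M\arabic*)]
\item Isotopy in $M_{n}$.
\item Sliding a component of $K$ or an arc of $T$ over another component of $K$,
keeping all tails.
\item Reordering or reversing components of $K$.
\item Replacing the tail of a component by another one.
\end{enumerate}
They preserve the normal subgroup generated by the classes of $K$. In (M4) the
two tails differ by a loop, which has a well-defined class in $H_{1}(\pi;\Z/2)$.
The \emph{defect} of a sequence of moves is the sum of these classes.

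\begin{proposition}\label{prop:reduced}
\leavevmode
\begin{enumerate}

\item If $r_{1},\dots,r_{m}$ normally generate $\tilde{R}$, then $\delta_{K}$
lands in $\oN$, and
\begin{gather*}
J(W,T)=\Phi_{K,T}\circ(\delta_{K}\otimes\id)
\end{gather*}
under the identification $\oD^{\otimes m}\otimes\oD^{\otimes m}\cong\one$ from
\eqref{eq:lambda}.

\item We have $\Phi_{K\sqcup H_{l},T}=\Phi_{K,T}\otimes h^{\otimes l}$.

\item A sequence of moves of defect zero does not change $\Phi_{K,T}$.

\end{enumerate}
\end{proposition}

\begin{proof}
For (a), note that $r_{i}^{*}(\oO^{+})$ kills $r_{i}^{*}(\delta)$. By
Lemma~\ref{lem:holonomy},
\begin{gather*}
\Psi(1\otimes\delta y_{1}\otimes\dots\otimes\delta y_{m}\otimes-)
=\Psi(\delta_{K}\otimes y_{1}\otimes\dots\otimes y_{m}\otimes-).
\end{gather*}
Both sides factor through $\oQ$ in each $y_{i}$. Insert $\nu$ and use
\eqref{eq:lambda}. Part (b) is the definition of $h$.

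For (c), move (M1) is clear, and (M3) follows from Lemma~\ref{lem:signs}.(b).
Consider a slide over $K_{j}$, and leave the color of the sliding strand
unrestricted. Isotope the band of the slide so that it runs to the bottom and
then up the tail of $K_{j}$. Using $\Delta$, cut the sliding strand into three
arcs, the middle one being parallel to the opened $K_{j}$. The diagrams before
and after the slide now arise from one and the same diagram, by putting
$\varepsilon(y)y_{j}$ respectively $yy_{j}$ into the slot of $K_{j}$. (The product
may be in the other order, and $y$ may carry an antipode.) By \eqref{eq:descent}
this slot factors through $\oQ$. The two results agree for $y_{j}=\nu$, since
$\nu$ is a two-sided integral. This settles (M2).

Move (M4) conjugates an opened component by an arc of some class
$\gamma\in\tilde{F}$. By \eqref{eq:descent} and Lemma~\ref{lem:signs}.(a), this
amounts to adding that arc to the diagram with color $\chi$. By
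Lemma~\ref{lem:holonomy} the effect is multiplication by $\gamma^{*}(\chi)$ on
$\oN$. The map $\gamma\mapsto\gamma^{*}(\chi)$ is a homomorphism to an abelian
group. It kills $z$ and all squares by Lemma~\ref{lem:signs}.(a), and modulo $\oI$
it kills $\tilde{R}$. So the total effect of a sequence of moves only depends on
its defect.
\end{proof}

\subsection{Delta functions}

The following form of Nakayama's lemma is the only place in the proof of the main
theorem where moderate growth is used.

\begin{lemma}\label{lem:nakayama}
Let $\oH$ be a commutative algebra in a symmetric tensor category of moderate
growth, and let $\oM$ be an ideal with $\oM^{2}=\oM$. Then
$\oH=\oM\oplus\Ann(\oM)$.
\end{lemma}

\begin{proof}
We may assume $\oM\neq 0$. For some $d$ we have
\begin{gather*}
d\cdot\dim\End(\oM^{\otimes(d-1)})>\dim\End(\oM^{\otimes d}),
\end{gather*}
since otherwise these dimensions would grow at least like $d!$. Let $c_{i}$ be the
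permutation of $\oM^{\otimes d}$ that moves the $i$th factor to the end. There is
then a relation
\begin{gather}\label{eq:relation}
\textstyle\sum_{i=1}^{d}(\xi_{i}\otimes\id_{\oM})\,c_{i}=0,
\qquad\xi_{i}\in\End(\oM^{\otimes(d-1)}),
\end{gather}
with $\xi_{j}\neq 0$ for some $j$.

The product $\oM\otimes\oM\to\oM$ is an epimorphism. Tensor it with $\oM^{*}$ and
pull back along the coevaluation. This gives an epimorphism $w\colon\oP\to\one$
and a morphism $v\colon\oP\otimes\oM\to\oM\otimes\oM$ with $\mu v=w\otimes\id$.
Hence
\begin{gather*}
\varphi=w\otimes 1\otimes\id-v\colon\oP\otimes\oM\to\oH\otimes\oM
\end{gather*}
satisfies $\mu\varphi=0$. Apply $\varphi$ in all of the $d$ slots except the
$j$th, and multiply the outputs in $\oH$ together. Then apply
\eqref{eq:relation} to the $d$ factors $\oM$, and let $\oH$ act on the last one.
The terms with $i\neq j$ vanish, because $\oH$ is commutative and
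$\mu\varphi=0$. So the $j$th term vanishes as well. This means that
\begin{gather*}
(\id_{\oH}\otimes\xi_{j})\,\varphi^{\otimes(d-1)}\colon
(\oP\otimes\oM)^{\otimes(d-1)}\to\oH\otimes\oM^{\otimes(d-1)}
\end{gather*}
lands in $\Ann(\oM)\otimes\oM^{\otimes(d-1)}$. Modulo $\oM$ in the first factor,
this morphism is the unit of $\oH$ tensored with the non-zero morphism
$\xi_{j}(w\otimes\id)^{\otimes(d-1)}$. Therefore the unit lies in
$\oM+\Ann(\oM)$. This sum kills $\oM\cap\Ann(\oM)$, so the intersection is zero.
\end{proof}

Since objects have finite length, the powers of $\oI$ stabilize at an ideal
$\oI^{\infty}$. Lemma~\ref{lem:nakayama} gives
\begin{gather}\label{eq:intersection}
\oI^{\infty}\cap\oN=0.
\end{gather}

\begin{proposition}\label{prop:delta}
Let $r_{1},\dots,r_{m}$ normally generate $\tilde{R}$. Let
$r_{1}',\dots,r_{m}'\in\tilde{R}$ be such that the images of $r_{i}$ and $r_{i}'$
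in $F$ agree modulo $[R,R]$. Then
$\delta_{r_{1},\dots,r_{m}}-\delta_{r_{1}',\dots,r_{m}'}$ lands in $\oI^{\infty}$.
If the $r_{i}'$ also normally generate $\tilde{R}$, then the two delta functions
are equal.
\end{proposition}

\begin{proof}
Since $z$ is central, we have $[R,R]=[\tilde{R},\tilde{R}]$. Hence
$r_{i}'\in r_{i}[\tilde{R},\tilde{R}]z^{e_{i}}$ with $z^{e_{i}}\in\tilde{R}$. If
$z\in\tilde{R}$ and $z^{*}\neq\varepsilon$, then $z^{*}(\oO^{+})$ is the unit of
$\oA$, so $\oI^{\infty}=\oA$ and the first claim is trivial. Otherwise
$(z^{e_{i}})^{*}=\varepsilon$ for all $i$, which we now assume.

For $r\in\tilde{R}$, the difference $r^{*}-\varepsilon$ takes values in $\oI$.
Modulo $\oI^{2}$, it depends additively on $r$, and so it vanishes on
commutators. Thus $r_{i}^{*}\equiv r_{i}'^{*}$ modulo $\oI^{2}$.

Let $\oH=\oO^{\otimes m}$ and $\mathfrak{m}=\oH^{+}$. Let $u,u'\colon\oH\to\oA$ be
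the algebra morphisms given by the $r_{i}^{*}$ and the $r_{i}'^{*}$. They agree
modulo $\oI^{2}$, and $u(\mathfrak{m})$ generates $\oI$. Choose $d\geq 0$ minimal
with $\mathfrak{m}^{d+1}=\mathfrak{m}^{d+2}$, so that $\oI^{d+1}=\oI^{\infty}$. By
Lemma~\ref{lem:nakayama}, $\oH=\mathfrak{m}^{d+1}\oplus\oH_{0}$ for an ideal
$\oH_{0}$. Then $\mathfrak{m}^{d}\cap\oH_{0}$ is non-zero and killed by
$\mathfrak{m}$. By (H2) it is the image of the integral $\delta^{\otimes m}$.
Changing one factor of a product at a time shows that $u-u'$ maps
$\mathfrak{m}^{d}$ into $\oI^{d+1}$. This proves the first claim.

Under the last assumption both delta functions land in $\oN$, and
\eqref{eq:intersection} applies.
\end{proof}

\section{Topological structure}\label{sec:topology}

In this section we prove the main result.

\subsection{Invariance under homeomorphisms}

\begin{theorem}\label{thm:main}
Let $\cB$ be a braided tensor category of moderate growth, and let
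$J\colon\HB\to\cB$ be a braided monoidal functor. If $(W,T)$ and $(W',T')$ are
homeomorphic, then $J(W,T)=J(W',T')$.
\end{theorem}

The proof rests on the following purely topological statement, which we establish
below.

\begin{proposition}\label{prop:align}
Let $f\colon(W,T)\to(W',T')$ be a homeomorphism. Up to $2$-equivalence, the two
pairs have diagrams $K\cup T$ and $K'\cup T'$ with the same dotted circles, where
$K$ and $K'$ are based links such that:
\begin{enumerate}

\item For some $l$, a sequence of moves of defect zero turns
$(K\sqcup H_{l})\cup T$ into $(K'\sqcup H_{l})\cup T'$. In particular, the classes
of $K$ and those of $K'$ generate the same normal subgroup $\tilde{R}$.

\item The words of corresponding components of $K$ and $K'$ agree modulo $[R,R]$.

\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take diagrams as in Proposition~\ref{prop:align}. By parts (b) and (c) of
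Proposition~\ref{prop:reduced} we have
$\Phi_{K,T}\otimes h^{\otimes l}=\Phi_{K',T'}\otimes h^{\otimes l}$. Since $h$ is
an isomorphism, $\Phi_{K,T}=\Phi_{K',T'}$. Proposition~\ref{prop:delta} gives
$\delta_{K}=\delta_{K'}$. We conclude by Proposition~\ref{prop:reduced}.(a).
\end{proof}

\subsection{Smoothing and torsion}

We use three known results.

\begin{enumerate}[label=(T\arabic*)]

\item A homeomorphism of compact polyhedra is a simple homotopy equivalence
\cite{Ch}.

\item Let $f\colon W\to W'$ be an orientation preserving homeomorphism of compact
connected oriented smooth $4$-manifolds that restricts to a diffeomorphism of the
boundaries. For some $k$ there is a homeomorphism $\sigma$ of $W\#k(\SxS)$,
supported in a submanifold $(S^{1}\times D^{3})\#k(\SxS)$, such that
$(f\#\id)\sigma$ is homotopic relative to the boundary to a diffeomorphism. This
is the precise form of Gompf's theorem \cite{Go84}: the map $\sigma$ cancels the
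Casson--Sullivan invariant of $f$. See \cite[Section 8.6]{FQ} and \cite{Ga}.

\item Consider two handle decompositions of a compact connected $4$-manifold,
relative to a ball in its boundary, without $0$- or $4$-handles. After adding
split cancelling pairs of indices $(1,2)$ and $(2,3)$ to both, they are related
by isotopies and handle slides. This is Cerf's theorem, with all births moved to
the beginning and all deaths to the end. See \cite{Ce}, \cite{Ki} and
\cite[Section 4.2]{GS}.

\end{enumerate}

To compute defects we use torsion. Suppose that two handlebodies have the same
$1$-handles and the same fundamental group $\pi=F/R$, based in the base ball.
Orientations and tails for their other handles give bases for the cellular chains
of the universal covers. A based homotopy equivalence that induces the identity
on $\pi$ then has a torsion in $K_{1}(\Z\pi)$, well-defined up to sign. Its
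determinant is a unit of $\Z[H_{1}(\pi)]$. If the equivalence is simple, then
this unit is $\pm\gamma$ with $\gamma\in H_{1}(\pi)$. We call the class of
$\gamma$ in $H_{1}(\pi;\Z/2)$ the \emph{parity} of the equivalence.

Parity is invariant under based homotopy and additive under composition. A slide
acts on chains by an elementary matrix, and a change of tail multiplies a basis
vector by a group element. So the parity of a sequence of moves is its defect. We
always give parallel tails to the two components of a Hopf link, and to the two
handles of a cancelling $(2,3)$-pair. The choice of this common tail does not
affect parities.

\begin{lemma}\label{lem:sigma}
If $W$ is a $2$-handlebody, then the homeomorphism $\sigma$ in (T2) has parity
zero.
\end{lemma}

\begin{proof}
The manifold $W\#k(\SxS)$ is homotopy equivalent to the wedge of $2k$ spheres and
a $2$-dimensional spine of $W$. By general position the spine misses the support
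of $\sigma$. On the spheres, $\sigma$ acts by an isometry $U(x)$ of the hyperbolic
form of rank $2k$ over $\Z[x^{\pm 1}]$, where $x$ generates
$\pi_{1}(S^{1}\times D^{3})$. We have $\det U(x)=\pm x^{e}$, and need to show that
$e$ is even.

The matrices $U(1)$ and $U(-1)$ are isometries of the same even unimodular
lattice, and they agree modulo $2$. The determinant of such an isometry is
determined by the Dickson invariant of its reduction modulo $2$. Hence
$\det U(1)=\det U(-1)$.
\end{proof}

\subsection{Aligning the diagrams}

\begin{lemma}\label{lem:commutator}
Let $K$ and $K'$ be based links in $M_{n}$ whose words generate the same normal
subgroup $R\subset F$. Let $f$ be a based simple homotopy equivalence of the
associated handlebodies that induces the identity on $\pi$. After adding
cancelling $(1,2)$-pairs to both diagrams and applying moves to $K$, the words of
corresponding components agree modulo $[R,R]$, and $f$ has parity zero.
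\end{lemma}

\begin{proof}
Regard $f$ as a cellular map of presentation complexes. After a homotopy it is the
identity on the common $1$-skeleton. It then acts on the $2$-chains of the
universal covers by an invertible matrix over $\Z\pi$, which is trivial in the
Whitehead group. Adding cancelling pairs stabilizes this matrix, so we may assume
that it is a product of elementary matrices and diagonal matrices with entries in
$\pm\pi$. These are realized by (M2), (M3) and (M4). Hence we can make the matrix
the identity, and the parity is then zero.

Corresponding $2$-cells now have the same boundary in the first homology of the
$1$-skeleton of the universal cover. This homology group is $R/[R,R]$, and the
boundary of a $2$-cell is the class of its word.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:align}]
Let $g$ be the diffeomorphism from (T2). We use it to regard the given diagrams,
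each with $H_{k}$ added, as two handle decompositions of one manifold.

\textit{Common $1$-handles.} Apply (T3), and absorb the new $(1,2)$-pairs into the
diagrams of $W$ and $W'$. Slides of $1$-handles are $2$-equivalences, so we may
draw both diagrams using the $1$-handles of $W$. Write $K$ and $K'$ for the
resulting links, and choose bases for them. Each $(2,3)$-pair consists of a split
$0$-framed unknot and a $3$-handle. We obtain a sequence of moves
\begin{gather}\label{eq:cerf}
K\sqcup H_{k}\sqcup U_{1}\sqcup\dots\sqcup U_{j}
\;\rightsquigarrow\;
K'\sqcup H_{k}\sqcup U_{1}'\sqcup\dots\sqcup U_{j}'.
\end{gather}
In particular, the classes of $K$ and of $K'$ generate the same normal subgroup
$\tilde{R}$. The maps $g$ and $f$ induce the identity on $\pi$.

Let $X$ be the $2$-handlebody described by either side of \eqref{eq:cerf}. The
$3$-handles are attached along spheres $\Sigma_{i}$ respectively $\Sigma_{i}'$ in
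$\partial X$, which are the capped spanning disks of $U_{i}$ and $U_{i}'$. By (T3)
the two systems of spheres are related by isotopies and slides. The parity of $g$
is the sum of the defect of \eqref{eq:cerf} and the changes of tails of the
$3$-handles. By Lemma~\ref{lem:sigma} it equals the parity of $f$.

\textit{Trading the $3$-handles.} Add a $0$-framed meridian $C_{i}$ to each
$U_{i}$. The left-hand side of \eqref{eq:cerf} becomes $K\sqcup H_{l}$ with
$l=k+j$. In $\partial X$, the curve $C_{i}$ meets $\Sigma_{i}$ in one point and
misses the other spheres. We attach the tail of $C_{i}$ at this point, parallel to
the tail of the $3$-handle.

Carry the curves $C_{i}$ and the arcs $T$ along through \eqref{eq:cerf} and
through the isotopies of the spheres. In the diagram, this is a sequence of moves.
When $\Sigma_{i}$ slides over $\Sigma_{i'}$, the curve $C_{i'}$ acquires one
intersection with the new $\Sigma_{i}$. We remove it by sliding $C_{i'}$ over
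$C_{i}$ along an arc in that sphere.

In the end we obtain curves $C_{i}'$ dual to the spheres $\Sigma_{i}'$, and arcs
$T''$ that miss these spheres. Thus $U_{i}'$ is a $0$-framed meridian of $C_{i}'$.
The tail of $C_{i}'$ changes together with that of the $i$th $3$-handle. So the
total defect of our moves is the parity of $g$, which is the parity of $f$. If we
erase all $U_{i}'$ and $C_{i}'$, then $T''$ is isotopic to $g(T)=T'$ in
$\partial W'$.

\textit{Splitting off Hopf links.} Moves preserve $\tilde{R}$, so the class of
$C_{i}'$ lies in $\tilde{R}$. By sliding $C_{i}'$ over components of $K'$ we make
this class trivial. Then $C_{i}'$ is null-homotopic in the complement of the
dotted circles, and its framing is even.

Slides over the meridian $U_{i}'$ realize any crossing change between $C_{i}'$ and
an undotted strand, including $C_{i}'$ itself, and any even change of its framing
\cite[Section 5.1]{GS}. So $C_{i}'\cup U_{i}'$ splits off as a $0$-framed Hopf
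link. None of this affects $K'\cup T''$ or the defect. Finally, isotopies and
slides over $K'$ turn $T''$ into $T'$. We have found a sequence of moves as in
(a), whose defect is the parity of $f$.

\textit{Matching the words.} Apply Lemma~\ref{lem:commutator}, which is possible
by (T1). The new cancelling pairs lie in a small ball that our moves avoid. The
moves applied to $K$ change the defect of the sequence and the parity of $f$ by
the same amount. Afterwards (b) holds and the parity of $f$ is zero. Hence the
defect is zero as well.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Invariants of exponential rank}

Let $Z$ be a $\kk$-valued invariant of $2$-equivalence classes. We call it
\emph{multiplicative} if $Z(B^{4})=1$ and $Z(W\natural W')=Z(W)Z(W')$. Let
$\rho_{Z}(g)$ be the rank of the infinite matrix
\begin{gather*}
\big(Z(W_{2}\circ W_{1})\big),\qquad
W_{1}\in\HB(0,g),\quad W_{2}\in\HB(g,0).
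\end{gather*}
Geometrically, $W_{2}\circ W_{1}$ is obtained by gluing along a $3$-dimensional
handlebody of genus $g$ in the boundaries.

\begin{theorem}\label{thm:rank}
Let $Z$ be multiplicative, and assume that $\rho_{Z}(g)\leq C^{g}$ for some
constant $C$.
\begin{enumerate}

\item The invariant $Z$ only depends on the oriented homeomorphism type.

\item If $Z$ only depends on the group presentation defined by the handles, then
it only depends on the simple homotopy type of the presentation complex.

\end{enumerate}
\end{theorem}

\begin{proof}
Linearize $\HB$, and factor out all morphisms for which $Z$ vanishes on every way
of closing them up. In the quotient we have $\End(\one)=\kk$ by multiplicativity,
and the space of morphisms $a\to b$ has dimension $\rho_{Z}(a+b)$. Its additive
idempotent completion is thus a rigid braided category of moderate growth. By
\cite{EP}, nilpotent endomorphisms in such a category have trace zero, and its
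semisimplification is a braided tensor category of moderate growth. We obtain a
functor $J$ as in Theorem~\ref{thm:main} with $J(W)=Z(W)$. This proves (a).

In (b), crossings and framings are irrelevant, and we take all framings to be
even. We have $\omega=\varepsilon\otimes\varepsilon$, so $\oQ=\one$ and $\nu$ is a
multiple of the unit. Hence $\Phi_{K,\emptyset}$ only depends on $\tilde{R}$ and
on the number of components of $K$.

Given a simple homotopy equivalence, add the generators of each presentation to
the other one, with cancelling relators that express the induced isomorphism of
fundamental groups. We are then in the situation of Lemma~\ref{lem:commutator}.
Propositions~\ref{prop:delta} and \ref{prop:reduced}.(a) finish the proof.
\end{proof}

A balanced presentation of the trivial group has a contractible presentation
complex. So an invariant as in (b) takes the value $1$ on every potential
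counterexample to the Andrews--Curtis conjecture.

\subsection{Finite ribbon categories}

A unimodular finite ribbon category is \emph{chromatic non-degenerate} if a
$0$-framed meridian colored by $\lambda$ acts non-trivially on the projective
cover of $\one$. Under this condition, \cite{CGHP} extends the invariant over
$3$-handles, to a possibly non-compact TQFT and an invariant of closed
$4$-manifolds. (There, coloring by $\lambda$ is expressed through a chromatic
morphism.)

\begin{corollary}
Let $\cB$ be a unimodular finite ribbon category over $\kk$.
\begin{enumerate}

\item Its invariant of $2$-handlebodies with ribbon graphs in the boundary is a
homeomorphism invariant. In particular, it does not depend on the handle
decomposition.

\item If $\cB$ is chromatic non-degenerate, then $J(\SxS)\neq 0$. The associated
TQFT takes equal values on oriented cobordisms that are homeomorphic relative to
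the boundary, and on homeomorphic closed oriented $4$-manifolds.

\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:main} and Example~\ref{ex:finite}. In (b)
we have $\omega(\lambda\otimes-)\neq 0$, that is, $q\lambda\neq 0$. So
$J(\SxS)\neq 0$ by \eqref{eq:vanishing}. A connected sum with $\SxS$ adds a split
Hopf link, and multiplies the value of the TQFT by this scalar. Now apply (T2).
\end{proof}

\subsection{The mixed case}

Finally, we show that vanishing on $\SxS$ forces much more vanishing.

\begin{proposition}\label{prop:zero}
Let $J$ be as in Theorem~\ref{thm:main}, with $J(\SxS)=0$. Then $J(W,T)=0$
whenever $W$ is simply connected and $b_{2}(W)>0$.
\end{proposition}

\begin{proof}
We have $R=F$, and $K$ has $m>n$ components. After slides, the word of the first
component lies in $[F,F]=[R,R]$. Apply Proposition~\ref{prop:delta} with
$r_{1}'=1$ and $r_{i}'=r_{i}$ for $i>1$. The second delta function is zero, since
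$\varepsilon\delta=0$ by \eqref{eq:vanishing}. Hence $\delta_{K}$ lands in
$\oI^{\infty}\cap\oN=0$, and Proposition~\ref{prop:reduced}.(a) applies.
\end{proof}

Let $\kk$ have characteristic $p$, and let $\zeta\neq\pm 1$ be a root of unity with
a chosen square root. We write $\Ver^{\zeta}_{p^{(d)}}$ for the mixed Verlinde
category of height $d$ from \cite{STWZ}, indexed as in \cite{De}. It is a finite
ribbon category. Its projective objects are images of tilting modules, which are
self-dual, so it is unimodular.

\begin{corollary}
The invariant of $\Ver^{\zeta}_{p^{(d)}}$ is a homeomorphism invariant for all
$p$, $\zeta$ and $d$. If $p\geq 5$ and $d\geq 2$, then it vanishes on every simply
connected $2$-handlebody with $b_{2}>0$, with any ribbon graph in the boundary.
\end{corollary}

For $d=2$ and $\zeta$ of order four, the vanishing on $\SxS$,
$\mathbb{CP}^{2}$ and $\overline{\mathbb{CP}}{}^{2}$ is the main result of
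\cite{DH}.

\begin{proof}
The first claim is a case of Theorem~\ref{thm:main}. For $d\geq 2$, the M\"uger
center contains the fusion category $\Ver_{p}^{+}$, by \cite{De} and \cite{BEO}.
Its simple objects have dimensions $\pm 1,\pm 3,\dots,\pm(p-2)$. The image of its
coend in $\oL$ is a Hopf subalgebra $\oO'\subset\oO$.

Let $\delta'$ be the sum of the characters of these simple objects, weighted by
their dimensions. It is non-zero since irreducible characters are linearly
independent \cite{Sh17}, so it is the integral of $\oO'$. For $p\geq 5$ we have
\begin{gather*}
\varepsilon\delta'=1^{2}+3^{2}+\dots+(p-2)^{2}=\tfrac{1}{6}p(p-1)(p-2)=0
\quad\text{in }\kk.
\end{gather*}
Thus $q\delta'=0$. By Lemma~\ref{lem:injective}, $\lambda$ lands in the ideal
generated by $\delta'$, so $q\lambda=0$. We conclude by \eqref{eq:vanishing} and
Proposition~\ref{prop:zero}.
\end{proof}

\end{document}
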